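# Projections onto copies of $\ell_1^n$ at the critical distortion

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $\gamma(n,\lambda)$ be the supremum of the relative projection constants of the subspaces of real $L_1$ which are $\lambda$-isomorphic to $\ell_1^n$. We show that $\log\gamma(n,2)$ is of order $\sqrt{\log n}$. More generally, $\log\gamma(n,2+\epsilon)$ is of order $\sqrt{\log n}+\log n/\log(1/\epsilon)$, uniformly in $n$ and $0\le\epsilon\le 1/2$. The upper estimate comes from an extension theorem for operators into $\ell_q$, whose range of $q$ is also of the right order.

## I. Introduction

An isometric copy of $\ell_1^n$ in $L_1$ is the range of a contractive projection. Dor [D] proved that a $\lambda$-isomorphic copy is still well complemented if $\lambda<\sqrt2$, and for real scalars if $\lambda<1.6$ (see also [GKL, Section II]). Bourgain [B] proved that this fails for some large $\lambda$. His examples have projection constants growing like a power of $\log\log n$, and he raised the question of how large these constants can be. The general upper bound is the Kadec–Snobar estimate $\sqrt n$ [KS].

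Throughout, the scalars are real. Call $T:\ell_1^n\to L_1(\mu)$ a *$\theta$-embedding* if $\theta\|a\|_1\le\|Ta\|\le\|a\|_1$ for all $a$. Let $\gamma(n,\lambda)$ be the supremum, over all $(1/\lambda)$-embeddings, of the least norm of a projection from $L_1(\mu)$ onto the range. Our main result (Theorems 3.2 and 4.3) is that, for an absolute $c>0$ and all $n\ge2$ and $0\le\epsilon\le1/2$,
$$
c\,e^{c\Phi}\le\gamma(n,2+\epsilon)\le e^{10\Phi},\qquad
\Phi=\Phi(n,\epsilon)=\sqrt{\log n}+\frac{\log n}{\log(1/\epsilon)} .
$$
The second summand is read as $0$ when $\epsilon=0$. Thus the growth at distortion $2$ lies strictly between polylogarithmic and polynomial, and just above $2$ it is polynomial with an exponent of order $1/\log(1/\epsilon)$. Below $2$ the constants are bounded. That fact is elementary and we claim no priority for it; it appears among the closing remarks. Altogether, $\log\gamma(n,\lambda)$ is determined for all $n$ and $\lambda$ up to absolute multiplicative and additive constants. We do not find the best constants, and we do not treat complex scalars.

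In Section III we prove that if the distortion is at most $2+600^{-r}$, where $r\ge3$, then operators from the copy into $\ell_{r/(r-1)}$ extend to $L_1$, with a bound independent of $n$. Like Dor, we test the embedding on random signs, but our signs are correlated. Section II constructs them by Gaussian rounding, as in [GW], from a positive definite kernel on $\ell_r$. For matrices with two entries in each row, the corresponding passage from scalars to $\ell_r$ is Matoušek's extrapolation [Mat].

Section IV contains the matching examples. They use random signs and entropy estimates to approximate an $L_1$-norm with few coordinates, in the manner of [BLM] and [T], together with the local lemma argument of Bilu and Linial [BL]. Our matrices have three entries in each row. Incidence matrices of expanders would not suffice: their left inverses are oblivious routings, and Räcke's theorem [R] supplies one of norm $O(\log n)$.

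## II. Preparations for the upper estimate

For $b\in\mathbb R^n$ put
$$
|b|=\|b\|_1,\qquad m(b)=(2\|b\|_\infty-|b|)_+,\qquad R(b)=\mathbb E\Big|\sum_i s_ib_i\Big|,
$$
where the $s_i$ are independent uniform signs, and put
$$
\Delta(b)=\tfrac12\big(|b|+m(b)\big)-R(b).
$$
The function $R$ is a norm, invariant under permutations and changes of sign. For unit vectors $u_i$ in any normed space, the triangle inequality gives
$$
m(b)\le\Big\|\sum_i b_iu_i\Big\|. \tag{1}
$$

We call $b$ *tight* if it is of one of two types:

- Type I: $2\|b\|_\infty=|b|$.
- Type II: $2\|b\|_\infty<|b|$, and $b$ has exactly three nonzero coordinates.

Let $b\ge0$ be tight. For type I, with $b_1$ a largest coordinate, put $w_{1j}=b_j$ for $j>1$. For type II, with support $\{1,2,3\}$, put $w_{12}=(b_1+b_2-b_3)/2$, and define $w_{13}$ and $w_{23}$ symmetrically. All other $w_{ij}$ are zero. Then $w_{ij}\ge0$ and $\sum_{i<j}w_{ij}=|b|/2$, and direct inspection shows that for every choice of signs
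$$
\Big|\sum_i b_is_i\Big|=\frac{|b|}2+\sum_{i<j}w_{ij}s_is_j. \tag{2}
$$

**Proposition 2.1.** *For every $b$ we have $\Delta(b)\ge0$, and there is a tight $b'$ with $|b'|\le|b|$ and $|b-b'|\le m(b)+8\Delta(b)$.*

**Proof.** We may assume that $b_1\ge b_2\ge\dots\ge0$ and, adding zero coordinates, that $n\ge4$. The extreme points of $\{x\in[0,1]^n:|x|=k\}$ are the indicators of $k$-element sets. The value of $R$ on such an indicator is $1$ for $k=2$ and $3/2$ for $k=4$. Hence, for $x\ge0$,
$$
\|x\|_\infty\le\frac{|x|}2\ \Rightarrow\ R(x)\le\frac{|x|}2,\qquad\quad
\|x\|_\infty\le\frac{|x|}4\ \Rightarrow\ R(x)\le\frac{3|x|}8. \tag{3}
$$

If $2b_1\ge|b|$, take $b'=b-m(b)e_1$. It is of type I, and $R(b)\le m(b)+|b'|/2=(|b|+m(b))/2$.

Otherwise put $\alpha=|b|-2b_1>0$, $\tau=\sum_{i\ge4}b_i$ and $\sigma=\min(\alpha,\tau)/4$. We claim that $\sum_i\min(b_i,\sigma)\ge4\sigma$. If $b_3\ge\sigma$, the first three terms contribute $3\sigma$ and the others at least $\min(\tau,\sigma)=\sigma$. If $b_3<\sigma$, the terms with $i\ge4$ contribute $\tau\ge4\sigma$.

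So there is $y$ with $0\le y_i\le\min(b_i,\sigma)$ and $|y|=4\sigma$. Since $\|b-y\|_\infty\le b_1\le|b-y|/2$, (3) gives
$$
R(b)\le\frac{|b|-4\sigma}2+\frac{3\sigma}2=\frac{|b|}2-\frac\sigma2 .
$$
Thus $0\le\min(\alpha,\tau)\le8\Delta(b)$. If $\alpha\le\tau$, decrease the coordinates after the first by a total of $\alpha$; the result is of type I. If $\tau<\alpha$, delete the coordinates after the third. The result is of type II, because $b_2+b_3=b_1+\alpha-\tau>b_1$. ∎

Fix $r\ge3$ and put $\beta=12^{-r}$. For $t,t'\in\mathbb R$ and $x,y\in\ell_r$ define
$$
\varphi(t,t')=tt'\min(|t|,|t'|)^{r-2},\qquad K(x,y)=\sum_l\varphi\big(x(l),y(l)\big).
$$
The kernel $K$ is odd in each variable, and $K(x,x)=\|x\|^r$. It is positive semidefinite, because
$$
\varphi(t,t')=\int_0^\infty t1_{\{|t|>\rho\}}\;t'1_{\{|t'|>\rho\}}\,(r-2)\rho^{r-3}\,d\rho .
$$
In particular, $|K|\le1$ on pairs of unit vectors. The function $\varphi(\cdot,t')$ has Lipschitz constant at most $r|t'|^{r-1}$, so Hölder's inequality gives
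$$
|K(x,y)-K(x',y)|\le r\|x-x'\|\qquad\text{when }\|y\|=1. \tag{4}
$$

**Proposition 2.2.** *Let $b\ge0$ be tight, let $u_1,\dots,u_n$ be unit vectors in $\ell_r$, and put $z=\sum_ib_iu_i$. Then*
$$
\sum_{i<j}w_{ij}K(u_i,u_j)\le-\beta|b|+2r\|z\| .
$$

**Proof.** Suppose first that $b$ is of type I, with $b_1=|b|/2$. For all real $t,t'$,
$$
\varphi(t,t')\ge|t|^{r-2}tt'-(1-1/r)|t|^r .
$$
By homogeneity it is enough to check this for $t=1$. Then $\varphi(1,t')\ge t'$ unless $0<t'<1$, and in that range $t'\le(t')^r/r+1-1/r\le\varphi(1,t')+1-1/r$.

Let $J$ be the norming functional of $u_1$. Summing over coordinates, we get
$$
-K(u_1,u_j)=K(u_1,-u_j)\ge-J(u_j)-(1-1/r).
$$
Multiply by $b_j$ and sum over $j>1$. Since $\sum_{j>1}b_ju_j=z-b_1u_1$, this yields
$$
-\sum_{j>1}b_jK(u_1,u_j)\ge\frac{|b|}{2r}-\|z\|,
$$
which is stronger than the assertion.

Now let $b$ be of type II, supported on $\{1,2,3\}$, and let $*$ be the index of a largest coordinate. We claim that for real $t_1,t_2,t_3$ with $\sum b_it_i=0$,
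$$
G:=-\sum_{i<j}w_{ij}\varphi(t_i,t_j)\ge4^{-r}b_*|t_*|^r. \tag{5}
$$
After relabelling and a common change of sign, we may assume that $(t_1,t_2,t_3)=(\tau_1,-\tau_2,-\tau_3)$ with $\tau_1\ge0$ and $\tau_2\ge\tau_3\ge0$. Then $b_1\tau_1=b_2\tau_2+b_3\tau_3$. As $b_1\le b_2+b_3$, we have $\nu:=\min(\tau_1,\tau_2)\ge\tau_3$. Using $w_{13}=b_1-w_{12}$ and $w_{23}=b_2-w_{12}$, we find
$$
G=w_{12}\tau_1\tau_2\nu^{r-2}+\tau_3^{r-1}(w_{13}\tau_1-w_{23}\tau_2)=b_3\tau_3^r+w_{12}Q,
$$
where
$$
Q=\tau_1\tau_2\nu^{r-2}-\tau_3^{r-1}(\tau_1-\tau_2).
$$
We have $Q\ge\nu^r$. This is clear if $\tau_1\le\tau_2$, and otherwise $Q\ge\tau_1\nu^{r-1}-\nu^{r-1}(\tau_1-\nu)=\nu^r$. In particular, (5) holds if $*=3$.

Assume then that $\{1,2\}=\{*,\circ\}$. Since $b_*\ge b_3$, we have $w_{12}\ge b_\circ/2$. Also $\nu\ge\tau_*/2$: if $*=1$, then $b_1\tau_1\le2b_1\tau_2$, and if $*=2$, then $\tau_1\ge\tau_2$. There are two cases.

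If $\tau_3\ge\nu/2$, then
$$
G\ge(b_3+w_{12})\tau_3^r=\tfrac12|b|\tau_3^r\ge b_*(\tau_*/4)^r .
$$

If $\tau_3<\nu/2$, then $Q\ge\frac12\tau_1\tau_2\nu^{r-2}$. Moreover $b_\circ\tau_\circ\ge\frac12b_*\tau_*$. For $*=2$ this is immediate from $b_1\tau_1=b_2\tau_2+b_3\tau_3$, and for $*=1$ it follows from the same relation because $b_3\tau_3\le b_1\tau_1/2$. Therefore
$$
G\ge\tfrac14b_\circ\tau_\circ\tau_*\nu^{r-2}\ge2^{-r-1}b_*\tau_*^r .
$$
This proves (5).

We return to the vectors. If $\|z\|\ge|b|/6$, the assertion follows from $|K|\le1$. Otherwise replace $u_*$ by $u'=u_*-z/b_*$. Since $b_*\ge|b|/3$, we have $\|u'\|\ge1/2$, and the new triple satisfies the linear relation exactly. Summing (5) over coordinates shows that, for this triple, $\sum w_{ij}K$ is at most $-8^{-r}|b|/3\le-\beta|b|$. The two weights involving $*$ add up to $b_*$. So by (4), restoring $u_*$ changes the sum by at most $r\|z\|$. ∎

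**Corollary 2.3.** *Given unit vectors $u_1,\dots,u_n$ in $\ell_r$, there are random signs $s_1,\dots,s_n$ such that, for every $b\in\mathbb R^n$,*
$$
\mathbb E\Big|\sum_ib_is_i\Big|\le\frac{1-\beta^2}2\,|b|+3\Big\|\sum_ib_iu_i\Big\|+16\Delta(b).
$$

**Proof.** Let $g$ be a centered Gaussian vector with covariance $\beta K(u_i,u_j)+(1-\beta)\delta_{ij}$, and put $s_i=\operatorname{sign}g_i$. For $i\ne j$,
$$
\mathbb E s_is_j=\frac2\pi\arcsin\big(\beta K(u_i,u_j)\big)\le\frac2\pi\big(\beta K(u_i,u_j)+\beta^3\big).
$$
Write $z=\sum b_iu_i$, and suppose first that $b$ is tight. Since $K$ and $\arcsin$ are odd, we can absorb the sign of $b_i$ into $u_i$ and $s_i$, and so assume $b\ge0$. By (2) and Proposition 2.2,
$$
\mathbb E\Big|\sum_ib_is_i\Big|\le\frac{|b|}2+\frac2\pi\Big(-\beta^2|b|+2r\beta\|z\|+\frac{\beta^3}2|b|\Big)\le\frac{1-\beta^2}2|b|+\|z\| .
$$
For general $b$, apply this to the vector $b'$ of Proposition 2.1. Passing from $b'$ to $b$ costs at most $2|b-b'|$, which by (1) is at most $2\|z\|+16\Delta(b)$. ∎

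## III. Constructing projections

The signs of Corollary 2.3 depend on the vectors $u_i$ but not on $b$. We can therefore use the same signs at every point of the measure space.

**Proposition 3.1.** *Let $r\ge3$ and $\theta=\frac12-600^{-r}$. Let $T:\ell_1^n\to L_1(\mu)$ be a $\theta$-embedding, and put $f_i=Te_i$. Then for all $x_1,\dots,x_n\in\ell_r$,*
$$
\int\Big\|\sum_if_i(\omega)x_i\Big\|\,d\mu(\omega)\ge600^{-r}\sum_i\|x_i\| .
$$

**Proof.** Write $x_i=a_iu_i$ with $\|u_i\|=1$ and $a_i\ge0$, and normalize so that $\sum a_i=1$. Let $\eta$ be the integral to be estimated, and put $b(\omega)=(a_if_i(\omega))_{i\le n}$. Then $\int|b|\le1$, and
$$
\int\Big|\sum_ib_is_i\Big|\ge\theta\qquad\text{for every choice of signs.} \tag{6}
$$
Averaging (6) over independent signs gives $\int R(b)\ge\theta$. By (1), $\int m(b)\le\eta$. Hence
$$
0\le\int\Delta(b)\le\frac12-\theta+\frac\eta2 . \tag{7}
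$$
Now average (6) over the signs of Corollary 2.3. This gives
$$
\theta\le\frac{1-\beta^2}2+3\eta+16\Big(\frac12-\theta+\frac\eta2\Big),
$$
that is,
$$
\tfrac12\,144^{-r}\le17\cdot600^{-r}+11\eta .
$$
Since $(600/144)^r\ge(600/144)^3>56$, it follows that $\eta\ge600^{-r}$. ∎

**Theorem 3.2.** *(i) Let $r\ge3$, $q=r/(r-1)$ and $0\le\epsilon\le600^{-r}$. Let $T$ be a $\frac1{2+\epsilon}$-embedding of $\ell_1^n$, or of $\ell_1$, into $L_1(\mu)$. For every operator $U$ from the domain of $T$ into $\ell_q$, there is $V:L_1(\mu)\to\ell_q$ with $VT=U$ and $\|V\|\le600^r\|U\|$.*

*(ii) For $n\ge2$ and $0\le\epsilon\le1/2$, we have $\gamma(n,2+\epsilon)\le e^{10\Phi(n,\epsilon)}$.*

**Proof.** (i) Restricting to the union of the supports of the $f_i=Te_i$, we may assume that $\mu$ is $\sigma$-finite. Since $1/(2+\epsilon)\ge\frac12-600^{-r}$, Proposition 3.1 applies. It shows that
$$
\sum_if_i\otimes x_i\longmapsto\sum_i\langle Ue_i,x_i\rangle
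$$
is a well defined functional of norm at most $600^r\|U\|$ on a subspace of $L_1(\mu;\ell_r)$. A Hahn–Banach extension is represented by some $\psi\in L_\infty(\mu;\ell_q)$, and $\int f_i\psi=Ue_i$ for all $i$. Put $Vf=\int f\psi$.

(ii) Suppose that $r\ge3$ and $\epsilon\le600^{-r}$. Apply (i) to the formal identity from $\ell_1^n$ into $\ell_q$. Follow $V$ by the restriction to the first $n$ coordinates, which has norm $n^{1/r}$ as a map from $\ell_q$ into $\ell_1^n$. We obtain a left inverse $S$ of $T$, and $TS$ is a projection onto the range of $T$. Thus
$$
\gamma(n,2+\epsilon)\le600^rn^{1/r}.
$$
Choose $r=\min\{\sqrt{\log n},\ \log(1/\epsilon)/\log600\}$. Then $r\log600+(\log n)/r\le8\Phi$, which settles the case $r\ge3$. If $r<3$, then $\log n\le3(\log n)/r\le20\Phi$, and the Kadec–Snobar bound $\sqrt n$ suffices. ∎

## IV. Examples and closing remarks

We first show that any regular system of triples can be signed so as to give an embedding of distortion close to $2$. The error has to depend on the degree only, and not on the number of points.

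**Proposition 4.1.** *There is an absolute constant $C_0\ge1$ with the following property. Let $\mathcal E$ be a family of three-element subsets of a finite set $\mathcal V$, such that each point lies in exactly $d\ge2$ of them. Then there are signs $\zeta_{e,v}$, $v\in e\in\mathcal E$, for which the operator*
$$
(Ax)_e=\frac1d\sum_{v\in e}\zeta_{e,v}x_v
$$
*satisfies $(\frac12-C_0d^{-1/5})\|x\|_1\le\|Ax\|_1\le\|x\|_1$ for all $x\in\mathbb R^{\mathcal V}$.*

**Proof.** The upper estimate holds for all signs. For the lower one, choose the signs independently and uniformly, and put
$$
F_e(x)=\Big|\sum_{v\in e}\zeta_{e,v}x_v\Big|-R(x|_e).
$$
Let $G_e(x)=F_e(x)$ if $1\le\max_{v\in e}|x_v|<2$, and $G_e(x)=0$ otherwise. Then $F_e(x)=\sum_{j\in\mathbb Z}2^jG_e(2^{-j}x)$.

Let $\eta=1/\lceil d^{1/4}\rceil$ and $\mathcal G=\eta\mathbb Z\cap[-2,2]$. This grid has at most $8d$ nonzero points. Define $D$ by $D^2=18d\log(2400d^3)$. We claim that the signs can be chosen so that
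$$
\sum_eG_e(y)\ge-D\,\#\operatorname{supp}y\qquad\text{for all }y\in\mathcal G^{\mathcal V}. \tag{8}
$$

Call two points adjacent if they lie in a common triple. A triple meets at most one connected component of $\operatorname{supp}y$, so it is enough to obtain (8) for connected supports. For a connected set $W$ with $k$ points, let $B_W$ be the event that (8) fails for some $y$ with support $W$. For each such $y$, the sum in (8) has at most $dk$ nontrivial terms. They are independent and centered, and each ranges over an interval of length at most $6$. By Hoeffding's inequality,
$$
\mathbb P(B_W)\le(8d)^k\exp\Big(-\frac{D^2k}{18d}\Big)=(300d^2)^{-k}\le e^{-k}p_W,\qquad p_W:=(10d)^{-2k}.
$$

The adjacency graph has degrees at most $2d$, so a given point lies in at most $(6d)^k$ connected sets of size $k$. Hence $\sum_{W\ni v}p_W\le1/(10d)$ for every $v$. The triples meeting $W$ cover at most $3dk$ points, and $B_W$ is independent of the collection of all $B_{W'}$ for which $W'$ avoids these points. The product of $1-p_{W'}$ over the remaining $W'$ is at least
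$$
\exp\big(-2\cdot3dk/(10d)\big)\ge e^{-k}.
$$
So $\mathbb P(B_W)\le p_W\prod(1-p_{W'})$, with the product taken over the events on which $B_W$ may depend. This is the hypothesis of the Lovász local lemma [AS, Lemma 5.1.1]. With positive probability no $B_W$ occurs, which proves (8).

Fix such signs, and let $x$ be arbitrary. Obtain $y^j\in\mathcal G^{\mathcal V}$ from $2^{-j}x$ by truncating at $\pm2$ and rounding towards zero. Since $1$ and $2$ belong to the grid, this preserves the condition $1\le\max_{v\in e}|\cdot|<2$. If that condition holds, then $|G_e(2^{-j}x)-G_e(y^j)|\le6\eta$; if it fails, both terms vanish. Also $\operatorname{supp}y^j=\{v:|x_v|\ge\eta2^j\}$. Therefore
$$
\begin{aligned}
\sum_eF_e(x)&\ge-D\sum_j2^j\,\#\{v:|x_v|\ge\eta2^j\}-6\eta\sum_e\max_{v\in e}|x_v|\\
&\ge-\Big(\frac{2D}\eta+6\eta d\Big)\|x\|_1\ \ge\ -C_0d^{4/5}\|x\|_1 .
\end{aligned}
$$
Finally, $R(1,1,1)=3/2$. By symmetry and convexity, $R(x|_e)\ge\frac12\sum_{v\in e}|x_v|$, so $\sum_eR(x|_e)\ge\frac d2\|x\|_1$. ∎

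We apply this to systems without short cycles. Left inverses will be tested on vectors which decay geometrically along a tree. Vectors of this kind are used in [GMM] to study kernels of sparse matrices.

**Proposition 4.2.** *Let $d\ge2$ and $h\ge1$ be integers, let $0\le\delta\le1$, and assume that $\theta=\frac{1+\delta}2-C_0d^{-1/5}>0$. For some $n\le d^{250h}$ and some $N$, there is a $\theta$-embedding $T:\ell_1^n\to\ell_1^N$ such that every projection onto its range has norm at least $\theta/(\delta+2^{-h})$.*

**Proof.** We construct the triples by Margulis's method [Mar]. The matrices
$$
M=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad M'=\begin{pmatrix}1&0\\2&1\end{pmatrix}
$$
generate a free group, so the $3d$ conjugates $(M')^jM(M')^{-j}$, $1\le j\le3d$, are free. They and their inverses have Euclidean operator norm at most $75d^2$. Relabel them as $c_{i,t}$, with $1\le i\le d$ and $1\le t\le3$.

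Put $L=4h+4$, and choose a prime $p$ with $(75d^2)^L+1<p\le4(75d^2)^L$. No nontrivial reduced word of length at most $L$ in the $c_{i,t}$ is the identity in $\Gamma=SL_2(\mathbb F_p)$. Let $\mathcal V=\Gamma\times\{1,2,3\}$, and let $\mathcal E$ consist of the triples
$$
\{(gc_{i,t},t):t=1,2,3\},\qquad g\in\Gamma,\ 1\le i\le d .
$$
Each point lies in exactly $d$ triples, and $n=\#\mathcal V\le3p^3\le d^{250h}$. A cycle in the bipartite point–triple incidence graph gives a reduced relation of the same length among the $c_{i,t}$. Hence every ball of radius $2h+2$ in this graph is a tree.

Take $A$ from Proposition 4.1 and define
$$
Tx=\big(\delta x,(1-\delta)Ax\big)\in\ell_1^{\mathcal V}\oplus_1\ell_1^{\mathcal E}.
$$
This is a $\theta$-embedding.

For $v\in\mathcal V$, define $z_v\in\mathbb R^{\mathcal V}$ by starting with $z_v(v)=1$ and moving outward in the incidence graph. If a triple $e$ is at distance $2j+1$ from $v$ with $j<h$, and $u$ is its point nearest to $v$, put
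$$
z_v(u')=-\tfrac12\zeta_{e,u}\zeta_{e,u'}z_v(u)
$$
for each of its other two points $u'$. Put $z_v=0$ at distances greater than $2h$. Then $\|z_v\|_\infty=1$. Moreover, $(Az_v)_e=0$ unless $e$ is at distance exactly $2h+1$ from $v$, in which case $|(Az_v)_e|=2^{-h}/d$.

Let $S$ be any left inverse of $T$, and let $\rho$ run over $\mathcal V\cup\mathcal E$. Each column of $S$ has $\ell_1$-norm at most $\|S\|$, and $\#\mathcal E=dn/3$. Hence
$$
\begin{aligned}
n=\sum_v(STz_v)(v)&=\sum_\rho\sum_vS_{v\rho}(Tz_v)_\rho\\
&\le\|S\|\sum_\rho\max_v|(Tz_v)_\rho|\ \le\ \|S\|\,n(\delta+2^{-h}).
\end{aligned}
$$
If $P$ is a projection onto the range of $T$, then $T^{-1}P$ is a left inverse of norm at most $\|P\|/\theta$. The result follows. ∎

**Theorem 4.3.** *There is an absolute $c>0$ such that $\gamma(n,2+\epsilon)\ge c\,e^{c\Phi(n,\epsilon)}$ for all $n\ge2$ and $0\le\epsilon\le1/2$.*

**Proof.** The function $\gamma$ is nondecreasing in $\lambda$. It is also nondecreasing in $n$, since we can take the $\ell_1$-sum of an embedding with an identity operator. We use Proposition 4.2 twice, each time with $h=\lfloor\log n/(250\log d)\rfloor$.

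First take $d=\lceil\exp\sqrt{\log n}\,\rceil$ and $\delta=2C_0d^{-1/5}$. For large $n$ we have $\delta\le1$ and $h\ge1$, while $\theta=1/2$. Both $\delta$ and $2^{-h}$ are at most $C\exp(-c\sqrt{\log n})$. Therefore
$$
\gamma(n,2)\ge c\exp\big(c\sqrt{\log n}\big).
$$
Decreasing $c$ takes care of small $n$.

Next, for $\epsilon>0$, take $d=\lceil(8C_0/\epsilon)^5\rceil$ and $\delta=0$. Then $\theta\ge\frac12-\frac\epsilon8\ge\frac1{2+\epsilon}$ and $\log d\le C\log(1/\epsilon)$. Therefore
$$
\gamma(n,2+\epsilon)\ge\tfrac13\,2^h\ge\tfrac16\exp\Big(\frac{c\log n}{\log(1/\epsilon)}\Big);
$$
for $h=0$ the first inequality is trivial. The geometric mean of the two estimates gives the theorem. ∎

**Remark 1.** For $\lambda>5/2$, monotonicity and the Kadec–Snobar bound give $cn^c\le\gamma(n,\lambda)\le\sqrt n$.

For $\lambda<2$, note that (7) holds for every $\theta$-embedding and with any normed space in place of $\ell_r$. It gives $\eta\ge2\theta-1$. The duality argument of Theorem 3.2, applied with $\ell_\infty^n$, then yields $\gamma(n,\lambda)\le\lambda/(2-\lambda)$. On the other hand, we may add $\epsilon$ to the first choice of $\delta$ in the proof of Theorem 4.3. So for $0<\epsilon\le1/2$,
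$$
c\min\big\{\epsilon^{-1},e^{c\sqrt{\log n}}\big\}\le\gamma(n,2-\epsilon)\le\min\big\{2\epsilon^{-1},e^{10\sqrt{\log n}}\big\}.
$$
Thus the critical behaviour occupies a window of width $\exp(-\Theta(\sqrt{\log n}))$ on both sides of $2$.

**Remark 2.** The range of $r$ in Theorem 3.2(i) is optimal up to an absolute factor. Suppose that, at distortion $2+\epsilon$ with $0<\epsilon\le1/2$, operators into $\ell_{r/(r-1)}$ extend with a bound independent of $n$. Then $\gamma(n,2+\epsilon)=O(n^{1/r})$, and Theorem 4.3 forces $r\le C\log(1/\epsilon)$.

At distortion $2$ there is no upper restriction on $r$. The $\ell_1$-sum of our examples with $\theta=1/2$ is an uncomplemented subspace of $\ell_1$ which is $2$-isomorphic to $\ell_1$. Nevertheless, by Theorem 3.2(i), every operator from it into $\ell_q$, $1<q\le3/2$, extends to the whole space.

**Remark 3.** We do not know whether $\log\gamma(n,2)/\sqrt{\log n}$ has a limit. Identity (2) is specific to real signs, so the complex case requires a separate analysis.
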